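# Cover times of reversible Markov chains: scaling limits and a deterministic approximation scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, uniformly over all finite reversible Markov chains, every state has macroscopic local time shortly after the cover time. It follows that the cover time of any such chain is determined, up to a small error, by the local times at boundedly many states. There are three main applications.

- The expected cover time of an arbitrary graph has a deterministic polynomial-time approximation scheme. This answers a question of Ding, Lee and Peres.
- On every compact resistance space with continuous local times, the cover time is the first time at which the local times are positive everywhere. This proves a conjecture of Andriopoulos, Croydon, Margarint and Ménard.
- For chains converging to such a space, we identify all scaling limits of the cover time. We also give a necessary and sufficient condition for the local times and cover times to converge to those of the limit.

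## 1. Introduction

Let $X$ be an irreducible reversible continuous-time Markov chain on a finite set $V$, $|V|\ge2$, with rates $q$ and stationary law $\mu$. Let $R$ be the effective resistance for the conductances $c(x,y)=\mu(x)q(x,y)$, so that $R(x,y)$ is the commute time between $x$ and $y$. Put
$$L_t(x)=\frac1{\mu(x)}\int_0^t\mathbf 1_{\{X_s=x\}}ds,\qquad \sigma_x(u)=\inf\{t:L_t(x)>u\},\qquad \tau_\delta=\max_{x\in V}\sigma_x(\delta).$$
Thus $H_x=\sigma_x(0)$ is the hitting time of $x$, and $\tau_{\rm cov}=\tau_0$ is the cover time. Write $t_{\rm cov}=\max_xE_x\tau_{\rm cov}$.

The Gaussian free field $\eta$ is the centred Gaussian field with $E(\eta(x)-\eta(y))^2=R(x,y)$, pinned to zero at some point. For $A\subset V$ put $w(A)=E\max_A\eta$. This does not depend on the pinning. Throughout, $C$ and $c$ denote positive absolute constants.

### 1.1 Previous results

Ding, Lee and Peres [12] proved that $t_{\rm cov}\asymp w(V)^2$, and that blanket times are within a constant factor of $t_{\rm cov}$. When $\max R=o(t_{\rm cov})$, the cover time concentrates (Aldous [2]) and is asymptotic to $w(V)^2/2$ (Ding [11] for bounded-degree graphs and trees, Zhai [25] in general).

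Much less is known when $\max R\asymp t_{\rm cov}$, as on low-dimensional fractals and critical random graphs. Convergence of the measured resistance spaces implies convergence of the walks (Croydon [8]). It also implies convergence of the local times, under volume doubling [9] or under Noda's metric-entropy condition [21, 22]. Convergence of cover times does not follow, because a vertex may have been visited while its rescaled local time is negligible.

For this reason Croydon [7, Remark 7.4] asked for which limit processes
$$\tau_{\rm cov}=\inf\{t:L_t(x)>0\text{ for all }x\}\quad\text{a.s.}\tag{1.1}$$
He also noted that cover times converge on Sierpiński gasket graphs, whose walks embed in the limiting diffusion. Andriopoulos, Croydon, Margarint and Ménard [3] proved (1.1) for the Brownian continuum random tree and deduced convergence of cover times for graphs with that limit. This was applied to high-dimensional percolation in [5]. In [3, Problem 1] they conjecture (1.1) for all compact resistance spaces satisfying Noda's condition.

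On the algorithmic side, [12] gives a deterministic constant-factor approximation of $t_{\rm cov}$ and asks for a factor $1+\varepsilon$. This was achieved for trees by Feige and Zeitouni [14]. When $\max R=o(t_{\rm cov})$ it follows from Meka's algorithm [20] together with [11, 25]. For general dense graphs, Cooper, Frieze and Pegden [6] obtained a factor $2+o(1)$. Exact computation is #P-hard [1].

### 1.2 Results

Put $\Lambda(s)=\log\log\log(100s)$ for $s\ge1$.

**Theorem 1.** For every chain and every $0<\delta\le t_{\rm cov}$,
$$\max_xE_x[\tau_\delta-\tau_{\rm cov}]\le\frac{C\,t_{\rm cov}}{\sqrt{\Lambda(t_{\rm cov}/\delta)}}.$$

We do not claim that the rate is optimal. What matters is that it does not depend on the chain.

Let $t_{\rm bl}(\varepsilon)=\max_xE_x\inf\{t>0:\min_yL_t(y)>\varepsilon t\}$ be the blanket time.

**Corollary 2.** As $\varepsilon\downarrow0$, $t_{\rm bl}(\varepsilon)/t_{\rm cov}\to1$ uniformly over all chains.

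**Theorem 3.** For every $\varepsilon>0$ there is $k(\varepsilon)$ such that every chain has states $x_1,\dots,x_k$ and levels $u_1,\dots,u_k>0$, with $k\le k(\varepsilon)$, satisfying
$$\max_xE_x\Big|\tau_{\rm cov}-\max_{i\le k}\sigma_{x_i}(u_i)\Big|\le\varepsilon\,t_{\rm cov}.$$

**Theorem 4.** For every $\varepsilon>0$ there is a deterministic polynomial-time algorithm which, given a connected graph with positive rational edge weights, computes $t_{\rm cov}$ for its random walk within a factor $1+\varepsilon$.

For the remaining results, let $(F,R)$ be a compact resistance metric space with at least two points. Let $\mu$ be a probability measure of full support, and let $X$ be the associated Hunt process. Assume that $X$ has jointly continuous local times $L$. Equivalently, the free field $\eta$ on $F$ is continuous (see Section 6). Put $\tau_{\rm cov}=\inf\{t:X[0,t]=F\}$. For $\alpha:F\to[0,\infty)$ put
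$$T[\alpha]=\inf\{t:\sqrt{2L_t(x)}>\alpha(x)\text{ for all }x\in F\}.$$

**Theorem 5.** From every starting point, $\tau_{\rm cov}=T[0]$ almost surely. That is, (1.1) holds.

Now let $X^n$ be finite chains started at $\rho_n$, and suppose that $(V_n,R_n,\mu_n,\rho_n)\to(F,R,\mu,\rho)$ in the Gromov–Hausdorff–Prokhorov topology. By [8], the spaces can be embedded in one compact metric space so that $V_n\to F$, $\mu_n\to\mu$, $\rho_n\to\rho$ and $X^n\Rightarrow X$. Let $B(x,r)$ denote open balls in that space, and define
$$\alpha(x)=\lim_{r\downarrow0}\limsup_{n\to\infty}w\big(V_n\cap B(x,r)\big),\qquad x\in F.$$
This function is upper semicontinuous. Call the sequence *regular* if replacing $\limsup$ by $\liminf$ gives the same function. By a diagonal argument over a countable base of balls, every subsequence has a regular subsequence.

**Theorem 6.** (a) If the sequence is regular and $\sup_nw(V_n)<\infty$, then
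$$(X^n,\tau^n_{\rm cov})\Rightarrow(X,T[\alpha]),$$
and all moments of $\tau^n_{\rm cov}$ converge.

(b) Whether or not the sequence is regular, the following are equivalent:

1. $w(V_n)\to w(F)$.
2. $\alpha\equiv0$.
3. The local times are asymptotically equicontinuous: for all $t,\varepsilon>0$,
$$\lim_{r\downarrow0}\limsup_nP\Big(\sup_{s\le t}\ \max_{R_n(x,y)\le r}|L^n_s(x)-L^n_s(y)|>\varepsilon\Big)=0.$$
4. $\tau^n_{\rm cov}\Rightarrow\tau_{\rm cov}$.

By Lemma 7.1, condition 3 says that the local times converge in law, uniformly in space. So for compact spaces the entropy condition of [21] can be replaced by the convergence of a single number, and this is also necessary.

Nonzero $\alpha$ do occur. Attaching $n$ light leaves of resistance $a^2/(2\log n)$ to one vertex does not change the limit space, but it forces $\alpha\ge a$ at the corresponding point.

**Corollary 7.** Suppose that rescaled finite networks, deterministic or random, converge in law in the Gromov–Hausdorff–Prokhorov topology to a space with a measure of full support, and that they satisfy the entropy condition of [21, 22]. Then their rescaled cover times converge in law to the cover time of the limit.

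These hypotheses are verified in [21, 22] for the critical Erdős–Rényi graph, the critical configuration model, Galton–Watson trees with stable limits and random recursive gaskets. For example, on the largest component of $G(n,1/n)$, the cover time of simple random walk divided by $n$ converges in law. Its order was found in [4].

### 1.3 Idea of the proof

Let $L$ be the local time field of a covering path, and let $\phi$ be an independent free field. We study the minimiser of $L+\phi^2/2$.

Since a Gaussian field has only one minimiser, the signed isomorphism theorem shows that the set where $L$ is small has boundedly many clusters at each scale. At the minimiser, $\phi^2/2$ contains a Poisson family of excursions. Moving some of them into $L$ leaves the sum unchanged and, with positive probability, removes a cluster.

So if $\min L$ were often tiny, it would also often be of order $a^2$ for every intermediate scale $a$. These events are disjoint for well-separated scales, which gives a contradiction. The summation over scales is in the spirit of proofs that Brownian motion has no points of increase, such as [23].

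## 2. Tools

Write $d=\sqrt R$ and $R_*=\max R$. Let $\eta^x$ be the free field with $\eta^x(x)=0$. Let $\ell^x_u$ be the field $L_{\sigma_x(u)}$ under $P_x$. Its law depends only on the conductances. We use three known facts.

**(G) Gaussian concentration.** If $x\in A$ and $A$ has $d$-diameter at most $\Delta$, then $\max_A\eta^x$ has mean $w(A)$ and variance at most $\Delta^2$. Each of its tails at distance $\lambda$ from the mean is at most $e^{-\lambda^2/2\Delta^2}$.

**(E) Excursions.** We have $\ell^x_u=u\mathbf 1_x+\sum_{s\le u}e_s$. Here $(s,e_s)$ is a Poisson process of intensity $ds\otimes\mathbf n_x$, and $\mathbf n_x$ is a finite measure on nonnegative fields vanishing at $x$, with $\int e(y)\,\mathbf n_x(de)=1$ for $y\ne x$. Increasing events of a Poisson process are positively correlated (Harris's inequality, [15, Chapter 20]). Under $P_x$, the variable $L_{H_y}(x)$ is exponential with mean $R(x,y)$.

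**(RK) The signed Ray–Knight theorem** ([13] without signs; [17] and [18, §2.5] with signs). Let $h=\sqrt{2u}>0$. One can couple $\ell^x_u$ with two copies $\eta,\tilde\eta$ of $\eta^x$ so that $\eta$ is independent of $\ell_u^x$ and
$$(\tilde\eta+h)^2=\eta^2+2\ell^x_u,\qquad \tilde\eta(y)+h>0\ \text{ whenever }\ell^x_u(y)>0.$$

The next lemma uses the arguments of [12, 25]. Put $\tau_\delta(A)=\max_{y\in A}\sigma_y(\delta)$.

**Lemma 2.1.** Let $x\in A$, where $A$ has $d$-diameter at most $\Delta$. For any starting point, $\delta\ge0$ and $\lambda>0$,
$$P\Big(\Big|\sqrt{2L_{\tau_\delta(A)}(x)}-w(A)-\sqrt{2\delta}\Big|>\lambda\Big)\le6e^{-\lambda^2/8\Delta^2}.$$

*Proof.* Put $U=L_{\tau_\delta(A)}(x)$ and $g=\sqrt{2\delta}$. First start at $x$, and use (RK) with $h=\sqrt{2u}$.

If $U<u$, then $\ell^x_u>\delta$ on $A$, so $\tilde\eta+h>g$ on $A$. By (G), $P_x(\sqrt{2U}<w(A)+g-\lambda)\le e^{-\lambda^2/2\Delta^2}$.

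If $U>u$, then $\ell^x_u(y)\le\delta$ for some $y\in A$, which we choose as a function of $\ell^x_u$. With conditional probability at least $1/2$ we have $|\eta(y)|\le\Delta$, and then $\tilde\eta(y)+h\le g+\Delta$. Hence
$$P_x(\sqrt{2U}>w(A)+g+\lambda)\le2e^{-(\lambda-\Delta)_+^2/2\Delta^2}\le4e^{-\lambda^2/8\Delta^2}.$$

For a general starting point $z$, the strong Markov property lets us assume $z\in A$. The upper tail bound persists, by restarting at $H_x$. For the lower tail, under $P_x$ we have $U\le L_{H_z}(x)+U'$, where $U'$ has the law of $U$ under $P_z$. Therefore
$$P_z(\sqrt{2U}<w(A)+g-\lambda)\le P_x(\sqrt{2U}<w(A)+g-\lambda/2)+P_x(L_{H_z}(x)>\lambda^2/8)\le2e^{-\lambda^2/8\Delta^2}.\qquad\square$$

**Lemma 2.2.** We have $cR_*\le w(V)^2\asymp t_{\rm cov}$. For all $z,\rho\in V$, $\delta\ge0$ and integers $p\ge1$,
$$E_z\big(\tau_\delta+L_{\tau_\delta}(\rho)\big)^p\le p!\,C^p(t_{\rm cov}+\delta)^p.$$

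*Proof.* Considering two points gives $R_*\le2\pi w(V)^2$, and the commute time identity gives $R_*\le2t_{\rm cov}$. Lemma 2.1 with $A=V$ gives
$$E_zL_{\tau_\delta}(x)\le C(w(V)^2+\delta),\qquad w(V)^2\le C(E_zL_{\tau_0}(x)+R_*).$$
Average over $x$, using $\sum_x\mu(x)L_t(x)=t$. This proves the first claim and the case $p=1$.

After any time $t<\tau_\delta$, the remaining time is at most $\tau_\delta$ for the shifted path. With $A_t=t+L_t(\rho)$, the identity $A_\tau^p=p\int_0^\tau(A_\tau-A_t)^{p-1}dA_t$ and the Markov property now give the general case by induction. $\square$

## 3. The main estimate

**Proposition 3.1.** In a finite connected network fix $\rho$, let $M=\max_V\eta^\rho$, and suppose $EM^2\le T$. For $0<\delta\le T$,
$$\int_0^\infty P\big(0<\min_V\ell^\rho_u\le\delta\big)\,du\le\frac{CT}{\Lambda(T/\delta)}.$$

The proof occupies this section. Multiplying the conductances by $T$, we may assume $T=1$.

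### 3.1 Decomposition at the minimiser

Define $\sigma$-finite measures on $(0,\infty)^V$ and $\mathbb R^V$ by
$$\mathbb L=\int_0^\infty P(\ell^\rho_u\in\cdot\,,\ \min\ell^\rho_u>0)\,du,\qquad \mathbb M=\int_{\mathbb R}P(\eta^x+b\in\cdot)\,db.$$
The measure $\mathbb M$ does not depend on $x$, because $\eta^x$ has the law of $\eta^\rho-\eta^\rho(x)$. We must bound $\mathbb L(\min L\le\delta)$.

Let $(L,\phi)$ be the coordinates under $\mathbb Q=\mathbb L\otimes\mathbb M$. Put $\Psi=L+\phi^2/2$, and let $\xi$ be the first minimiser of $\Psi$ in a fixed ordering of $V$.

Fix $x\in V$. Let $\Gamma$ have law $e(\rho)\,\mathbf n_x(de)$ if $x\ne\rho$, and let $\Gamma=0$ if $x=\rho$. Take $\Gamma$, $(\ell^x_r)_{r\ge0}$ and $\eta^x$ independent, and set
$$Y^x_r=\Gamma+\ell^x_r,\qquad W^x_v=\{x\text{ is the first minimiser of }Y^x_v+(\eta^x)^2/2\}.$$
By the Mecke formula for Poisson processes, for measurable $G\ge0$,
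$$r\,E\,G(Y^x_r)=E[\ell^x_r(\rho)\,G(\ell^x_r)].\tag{3.1}$$

**Lemma 3.2.** For Borel sets $\mathcal E\subset(0,\infty)^V$ and $J\subset(0,\infty)\times\mathbb R$,
$$\mathbb Q\big(L\in\mathcal E,\ \xi=x,\ (L(x),\phi(x))\in J\big)=\iint_JP\big(Y^x_r\in\mathcal E,\ W^x_{r+b^2/2}\big)\,dr\,db.\tag{3.2}$$

*Proof.* For $\kappa\in(0,\infty)^V$, let $g_\kappa$ be the inverse of the network Laplacian plus $\operatorname{diag}\kappa$. This is the symmetric Green function with killing $\kappa$, and
$$\int_0^\infty Ee^{-\langle\kappa,\ell^x_u\rangle}du=g_\kappa(x,x).$$
Differentiating in $\kappa(y)$ gives $\int_0^\infty E[\ell^x_u(y)e^{-\langle\kappa,\ell^x_u\rangle}]\,du=g_\kappa(x,y)^2$, which is symmetric in $x$ and $y$. By uniqueness of Laplace transforms,
$$\int_0^\infty E[\ell^\rho_u(x)G(\ell^\rho_u)]\,du=\int_0^\infty E[\ell^x_r(\rho)G(\ell^x_r)]\,dr.$$
This is the rerooting invariance of the loop measure. Take $G(L)=\mathbf 1_{\mathcal E}(L)/L(x)$ and use (3.1) to get
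$$\mathbb L(\mathcal E)=\int_0^\infty P(Y^x_r\in\mathcal E)\,dr,\qquad\text{with }Y^x_r(x)=r.$$
Now write $\phi=\eta^x+b$. By (RK), $\phi^2/2$ has the law of $(\eta^x)^2/2+Y^x_{r+b^2/2}-Y^x_r$, and this field is independent of $Y^x_r$. This proves (3.2). $\square$

**Lemma 3.3.** For $0<a\le2$ and $0<\varepsilon\le1$,
$$\mathbb Q(\min\Psi\le a^2/2)\le Ca,\qquad \mathbb Q(\min\Psi\le a^2/2,\ |\phi(\xi)|\le\varepsilon a)\le Ca\sqrt\varepsilon.$$

*Proof.* Let $v=r+b^2/2\le2$ and $h=\sqrt{2v}$. Inequalities between fields are meant pointwise. Since $Y^x_r\le Y^x_v$, (3.1) and (RK) give
$$v\,P(Y^x_r>0,\ W^x_v)\le E\big[\ell^x_v(\rho);\ \ell^x_v>0,\ \ell^x_v+\eta^2/2\ge v\big]\le\tfrac12E\big[(\tilde\eta(\rho)+h)^2;\ \tilde\eta\ge0\big].$$
Indeed, on the middle event $\tilde\eta+h$ is positive and has square at least $h^2$.

Realise $\tilde\eta$ as $\eta^\rho-\eta^\rho(x)$. Then $\tilde\eta\ge0$ says that $x$ minimises $\eta^\rho$, and in that case $\tilde\eta(\rho)=-\min\eta^\rho$. The minimiser is a.s. unique, so
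$$\sum_xP(Y^x_r>0,\ W^x_v)\le\frac{E(M+h)^2}{2v}\le\frac Cv.$$
By (3.2), the second quantity in the lemma is at most
$$C\int_{|b|\le\varepsilon a}\int_0^{(a^2-b^2)/2}\frac{dr\,db}{r+b^2/2}=C\int_{|b|\le\varepsilon a}\log\frac{a^2}{b^2}\,db\le Ca\sqrt\varepsilon.$$
The first bound is the case $\varepsilon=1$. $\square$

### 3.2 The set of small local times

For $A\subset V$ and $t>0$ define
$$S(A,t)=\mathbb M(\exists y\in A:|\phi(y)|\le t)=E\operatorname{Leb}\big(\eta(A)+[-t,t]\big).$$
For a field $L$ put
$$Z_t(L)=\{y:L(y)\le t^2/2\},\qquad n_t(L)=S(Z_t(L),t)/t.$$
The quantity $n_t(L)$ is decreasing in $L$, and is at least $2$ when $Z_t(L)\ne\emptyset$. If $y\in Z_t(L)$ and $|\phi(y)|\le t$, then $\Psi(y)\le t^2$. Lemma 3.3 therefore gives
$$\int n_t\,d\mathbb L\le C\quad(t\le\sqrt2),\qquad \mathbb L(\min L\le1)\le C.\tag{3.3}$$

From now on $K\ge2$ is an integer.

**Lemma 3.4.** Suppose $S(A,t)\le Kt$. Then $A$ is a union of at most $K$ sets of $d$-diameter at most $2Kt$. Every nonempty $D\subset A$ of $d$-diameter at most $2Kt$ satisfies $w(D)\le8K^2t$.

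*Proof.* Suppose $y_1,\dots,y_j\in A$ are at mutual distances at least $Kt$. Let $N(b)=\#\{i:|\eta(y_i)-b|\le t\}$. Then $\int EN\,db=2tj$. For $i\neq i'$,
$$E\big(2t-|\eta(y_i)-\eta(y_{i'})|\big)_+\le\frac{4t^2}{\sqrt{2\pi}Kt}\le\frac{2t}K,$$
so $\int EN^2db\le2tj+2tj^2/K$. By Cauchy–Schwarz, $S(A,t)\ge2t/(1/j+1/K)$, which forces $j\le K$. A maximal separated set gives the required cover.

Now let $D=\{y_1,\dots,y_m\}$, $\Delta=2Kt$ and $M_i=\max_{l\le i}\eta^{y_1}(y_l)$. The means $EM_i$ increase from $0$ to $w(D)$ in steps of at most $\Delta$. So for each $b\in[0,w(D)]$ some $i$ has $E(M_i-b)^2\le2\Delta^2$, by (G). Hence $P(|M_i-b|\le2\Delta)\ge1/2$. As $M_i$ is a value of the field on $D$, we get $S(D,2\Delta)\ge w(D)/2$.

Finally, $S(D,s)/s$ is nonincreasing in $s$. Indeed, the $s$-neighbourhood of a finite subset of $\mathbb R$ has length $2s+\sum\min(\text{gap},2s)$. Thus $w(D)\le2S(D,2\Delta)\le4\Delta K=8K^2t$. $\square$

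**Lemma 3.5.** If $n_a(L)\le K$ and $L(x_0)\le a^2/4$, then
$$\mathbb M\big(\min\Psi\le a^2/2,\ d(\xi,x_0)\le264K^4a\big)\ge a/2.$$

*Proof.* Write $\phi=\eta^{x_0}+b$ and restrict to $|b|\le a/2$. Then $\Psi(x_0)\le a^2/2$. Hence $\xi\in Z_a(L)$ and $|\eta^{x_0}(\xi)|\le2a$.

Apply Lemma 3.4 to $\{y\in Z_a(L):d(y,x_0)>264K^4a\}$. Let $D$ be one of the resulting pieces and fix $y\in D$. The oscillation of $\eta^{x_0}$ on $D$ has mean $2w(D)\le16K^2a$. So
$$P\big(\min_D|\eta^{x_0}|\le2a\big)\le P\big(\operatorname{osc}_D\eta^{x_0}>64K^3a\big)+P\big(|\eta^{x_0}(y)|\le66K^3a\big)\le\frac1{2K}.$$
With probability at least $1/2$, therefore, $\xi$ lies in none of the at most $K$ pieces. Integrate over $b$. $\square$

**Lemma 3.6.** Let $x_0\in D$, $w(D)\le8K^2\theta$ and $\sqrt s\ge2304K^2\theta$, where $\theta>0$. For every $x\in V$,
$$P(\ell^x_s>\theta^2/2\text{ on }D)\ge\frac p8,\qquad p=\frac s{s+2R(x,x_0)}.$$

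*Proof.* Put $B=768K^2\theta$ and $u=9B^2/2\le s/2$. Apply (RK) at $x_0$ with $h=3B$. By Markov's inequality, with probability at least $23/24$ both $|\eta|$ and $|\tilde\eta|$ are at most $B$ on $D$. In that case $2\ell^{x_0}_u\ge3B^2>\theta^2$ on $D$. This settles the case $x=x_0$.

For $x\ne x_0$, the variable $I=\ell^x_s(x_0)$ is a sum of a Poisson$(s/R)$ number of exponentials of mean $R=R(x,x_0)$. Thus $EI=s$ and $EI^2=s^2+2sR$. The Paley–Zygmund inequality gives $P(I>s/2)\ge p/4$. Also $P(I>0)\le\min(1,s/R)\le3p$.

On $\{I>s/2\}$, the field $\ell^x_s$ dominates the local time accumulated between $H_{x_0}$ and $\sigma_{x_0}(u)$. That increment has the law of $\ell^{x_0}_u$ and is independent of the event $\{I>0\}=\{H_{x_0}<\sigma_x(s)\}$. The required probability is thus at least $p/4-3p/24=p/8$. $\square$

### 3.3 Removing one cluster

Fix $0<\theta<a\le1$. For $0\le j\le K$, let $\mathcal E_j$ be the set of positive fields $L$ such that

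- $n_\theta(L)\le K$, $n_a(L)\le K$ and $\min L\le a^2/2$;
- $Z_\theta(L)$ is a union of at most $j$ sets of $d$-diameter at most $2K\theta$.

Put $m_j=\mathbb L(\mathcal E_j)$, which is finite by (3.3). By Lemma 3.4, (3.3) and Markov's inequality,
$$m_0\le\mathbb L(\theta^2/2<\min L\le a^2/2),\qquad \mathbb L(\min L\le\theta^2/2)\le m_K+C/K.\tag{3.4}$$

**Lemma 3.7.** If $1\le j\le K$ and $5000K^2\theta/a\le\varepsilon\le1$, then
$$m_j\le C\sqrt\varepsilon+CK^9\varepsilon^{-2}m_{j-1}.$$

*Proof.* For $L\in\mathcal E_j\setminus\mathcal E_{j-1}$, write $Z_\theta(L)$ as a union of $j$ sets of diameter at most $2K\theta$. Choose one of them, $D(L)$, and a point $x_0(L)\in D(L)$. Make these choices as functions of $Z_\theta(L)$. Lemma 3.4 gives $w(D(L))\le8K^2\theta$. Set
$$\mathcal G_x=\{L\in\mathcal E_j\setminus\mathcal E_{j-1}:d(x,x_0(L))\le264K^4a\},$$
$$J=\{(r,b):r>0,\ r+b^2/2\le a^2/2,\ |b|>\varepsilon a\}.$$
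Throughout, write $v=r+b^2/2$. Lemmas 3.5, 3.3 and 3.2 give
$$\frac a2(m_j-m_{j-1})\le Ca\sqrt\varepsilon+\sum_x\iint_JP(Y^x_r\in\mathcal G_x,\ W^x_v)\,dr\,db.\tag{3.5}$$

Fix $x$ and $(r,b)\in J$, and put $r'=r+b^2/4$. Condition on $\eta^x$ and on $Y^x_r=L\in\mathcal G_x$. Both $W^x_v$ and
$$\mathcal H=\{Y^x_{r'}-Y^x_r>\theta^2/2\text{ on }D(L)\}$$
are increasing events of the excursions indexed by $(r,v]$. For $W^x_v$, this holds because excursions add nothing at $x$.

Lemma 3.6, with $s=b^2/4\ge\varepsilon^2a^2/4$, shows that $\mathcal H$ has conditional probability at least $c\varepsilon^2K^{-8}$.

On $\mathcal H$ we have $Y^x_{r'}\in\mathcal E_{j-1}$. Indeed, $n_\theta$ and $n_a$ have not increased, the set $D(L)$ has been removed from $Z_\theta$, and $Y^x_{r'}(x)=r'\le a^2/2$. Harris's inequality now gives
$$c\varepsilon^2K^{-8}\,P(Y^x_r\in\mathcal G_x,\ W^x_v)\le P(Y^x_{r'}\in\mathcal E_{j-1},\ W^x_v).$$

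The map $(r,b)\mapsto(r',b')=(r+b^2/4,\ b/\sqrt2)$ is injective, satisfies $r'+b'^2/2=v$, and has $dr\,db=\sqrt2\,dr'db'$. By (3.2),
$$\sum_x\iint_JP(Y^x_{r'}\in\mathcal E_{j-1},\ W^x_v)\,dr\,db\le\sqrt2\,\mathbb Q(L\in\mathcal E_{j-1},\ \min\Psi\le a^2/2)\le\sqrt2\,Ka\,m_{j-1}.$$
The last step uses $\mathbb M(\min\Psi\le a^2/2)\le a\,n_a(L)$. Substituting in (3.5) proves the lemma. $\square$

*Proof of Proposition 3.1.* Let $K$ be large, and put $\beta=\exp(-6^K)$ and $N=\lceil C/\beta\rceil$, with $C$ from (3.3). The $N$ events
$$\{\beta^{2i+2}/2<\min L\le\beta^{2i}/2\},\qquad0\le i<N,$$
are disjoint, so one of them has $\mathbb L$-measure at most $\beta$. For that $i$ take $a=\beta^i$ and $\theta=\beta a$. Then $m_0\le\beta$.

Let $\beta_j=\beta^{5^{-j}}$. At step $j$ apply Lemma 3.7 with $\varepsilon=\beta_j^2$. This is allowed for large $K$, since $\varepsilon\ge\beta^{2/5}$. As $\sqrt\varepsilon=\varepsilon^{-2}\beta_{j-1}=\beta_j$, induction gives $m_j\le(CK^9)^j\beta_j$. In particular,
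$$m_K\le(CK^9)^K\exp\big(-(6/5)^K\big)\le1/K$$
for large $K$. By (3.4), $\mathbb L(\min L\le\beta^{2N}/2)\le C/K$.

Since $\Lambda(2\beta^{-2N})\le CK$, the proposition follows for small $\delta$. For the remaining $\delta$ it follows from (3.3). $\square$

## 4. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Fix a starting point $\rho$ and a number $T\ge t_{\rm cov}$. Write $\Lambda=\Lambda(t_{\rm cov}/\delta)$. Add a vertex $o$ to the network, with conductances
$$c(o,z)=\big(\mu(z)+\mathbf 1_{\{z=\rho\}}\big)/T.$$

Resistances within $V$ do not increase, and the resistance from $o$ to $\rho$ is at most $T$. By the Sudakov–Fernique inequality and (G), the maximum of the new free field pinned at $o$ has mean at most $\sqrt T+w(V)$ and variance at most $T+R_*$. Its second moment is therefore at most $CT$. Proposition 3.1 gives
$$\int_0^\infty P(0<\min\ell^o_u\le\delta)\,du\le CT/\Lambda.\tag{4.1}$$

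Excursions from $o$ occur at rate $2/T$. So the probability that exactly one has occurred by local time $u$ integrates over $u$ to $T/2$. An excursion enters $V$ at $\rho$ with probability at least $1/2$. Its local times on $V$ are then those of $X$ under $P_\rho$, killed at a time $\zeta$ with
$$P(\zeta>t\mid X)=e^{-A_t/T},\qquad A_t=t+L_t(\rho).$$
If $\tau_0<\zeta\le\tau_\delta$, then $0<\min_VL_\zeta\le\delta$. Hence (4.1) implies
$$\frac C\Lambda\ge P_\rho(\tau_0<\zeta\le\tau_\delta)=E_\rho\big[e^{-A_{\tau_0}/T}-e^{-A_{\tau_\delta}/T}\big]\ge\frac1{eT}E_\rho[\tau_\delta-\tau_0;\ A_{\tau_\delta}\le T].$$
By Lemma 2.2, $E_\rho[\tau_\delta;\ A_{\tau_\delta}>T]\le E_\rho A_{\tau_\delta}^2/T\le Ct_{\rm cov}^2/T$. Thus
$$E_\rho[\tau_\delta-\tau_0]\le CT/\Lambda+Ct_{\rm cov}^2/T.$$
Take $T=t_{\rm cov}\max(1,\sqrt\Lambda)$, and note that $\Lambda\ge0.4$. $\square$

*Proof of Corollary 2.* Clearly $t_{\rm bl}(\varepsilon)\ge t_{\rm cov}$. Let $\delta=\sqrt\varepsilon\,t_{\rm cov}$ and $m=\max_xE_x\tau_\delta$. By Theorem 1, $m=(1+o(1))t_{\rm cov}$ uniformly over chains.

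Let $S_0=0$, and let $S_{k+1}-S_k$ be the time $\tau_\delta$ for the path restarted at $S_k$. Then $L_{S_k}\ge k\delta$ everywhere. So the blanket condition holds at $S_N$, where $N=\min\{k\ge1:S_k<k\delta/\varepsilon\}$. For every $n$,
$$(E[N\wedge n]-1)\,\delta/\varepsilon\le ES_{N\wedge n}\le m\,E[N\wedge n].$$
For small $\varepsilon$ it follows that $t_{\rm bl}(\varepsilon)\le m/(1-\varepsilon m/\delta)=(1+o(1))t_{\rm cov}$. $\square$

## 5. Proofs of Theorems 3 and 4

**Lemma 5.1.** Let $V=\bigcup_iA_i$, where $A_i$ has $d$-diameter at most $\Delta_i$, and let $x_i\in A_i$. Let $\lambda>0$, $\delta=25\lambda^2/2$ and $w(A_i)+\lambda\le h_i\le w(A_i)+3\lambda$. From any starting point,
$$P\Big(\tau_{\rm cov}\le\max_i\sigma_{x_i}(h_i^2/2)\le\tau_\delta\Big)\ge1-12\sum_ie^{-\lambda^2/8\Delta_i^2}.$$

*Proof.* By Lemma 2.1, with at least the stated probability, every $i$ satisfies
$$\sqrt{2L_{\tau_0(A_i)}(x_i)}\le w(A_i)+\lambda,\qquad\sqrt{2L_{\tau_\delta(A_i)}(x_i)}\ge w(A_i)+4\lambda.$$
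Then $\tau_0(A_i)\le\sigma_{x_i}(h_i^2/2)\le\tau_\delta(A_i)$. Take the maximum over $i$. $\square$

*Proof of Theorem 3.* Rescale time so that $c\le t_{\rm cov}\le1$. Then $w(V)\le C$. We construct a cover by the stopping argument that De, Nadimpalli, O'Donnell and Servedio [10] used for Gaussian suprema.

Talagrand's majorizing measure theorem [24] provides partitions $\mathcal A_j$ of $V$ with $|\mathcal A_j|\le2^{2^j}$ and
$$\sum_{j\ge0}2^{j/2}\operatorname{diam}_d\mathcal A_j(x)\le Cw(V)\le C_0\quad\text{for all }x.$$
Here $\mathcal A_j(x)$ is the cell containing $x$. Given $\gamma>0$, for each $x$ some term with $j\le C_0/\gamma$ is at most $\gamma$. Consequently:

> (∗) $V$ is covered by closed $d$-balls of radii $\gamma2^{-j/2}$, $0\le j\le C_0/\gamma$, with at most $2^{2^j}$ balls of the $j$-th radius.

Given a small $\lambda>0$, choose $\gamma=\gamma(\lambda)$ so that $\sum_{j\ge0}2^{2^j}\exp(-\lambda^22^j/32\gamma^2)\le\lambda$. Let $A_1,\dots,A_k$ be any cover as in (∗), with centres $x_i$. The number $k$ is bounded in terms of $\lambda$.

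Choose $h_i$ as in Lemma 5.1 and put $\Sigma=\max_i\sigma_{x_i}(h_i^2/2)$. Then $\tau_{\rm cov}\le\Sigma\le\tau_\delta$ with probability at least $1-12\lambda$. By Lemma 2.2, $\Sigma$ and $\tau_{\rm cov}$ have second moments at most $C$. Therefore
$$E_x|\Sigma-\tau_{\rm cov}|\le E_x[\tau_\delta-\tau_{\rm cov}]+C\sqrt\lambda.\tag{5.1}$$
By Theorem 1, this tends to zero with $\lambda$, uniformly over chains. $\square$

*Proof of Theorem 4.* The discrete-time walk has the same expected cover times as the continuous-time walk with jump rate one, so we work with the latter.

Meka's theorem [20] states that, for fixed $\varepsilon'>0$ and given vectors $v_i$, the number $E\max_i|\langle v_i,g\rangle|$, with $g$ a standard Gaussian vector, can be computed within a factor $1+\varepsilon'$ in deterministic polynomial time. It applies to
$$2w(A)=E\max_{y,z\in A}|\eta(y)-\eta(z)|,$$
after factorising the rational covariance matrix of $\eta$ to polynomially many bits.

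Fix small rational $\lambda$ and $\gamma(\lambda)$ as above, and a large integer $N=N(\lambda)$. The algorithm is as follows.

1. Compute $R$ and approximate $w(V)$. Using Lemma 2.2, rescale time by a rational factor so that $c\le t_{\rm cov}\le1$.
2. Find a cover $A_1,\dots,A_k$ as in (∗) by exhaustive search over the centres $x_i$. Since $k$ is bounded, this takes polynomial time.
3. Compute rationals $h_i$ with $|h_i-w(A_i)-2\lambda|\le\lambda/2$. Put $n_i=\lceil Nh_i^2/2\rceil$.
4. Attach $k$ counters to the chain. Counter $i$ starts at $0$ and, while $X=x_i$, increases by one at rate $N/\mu(x_i)$ until it reaches $n_i$. Let $\Sigma'$ be the time at which all counters are full. Output $\max_xE_x\Sigma'$ in the original time units.

The chain with counters has $|V|\prod_i(n_i+1)=O_\lambda(|V|)$ states and rational rates. So the mean absorption times $E_x\Sigma'$ are found exactly by solving a linear system of polynomial size.

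For correctness, note that $\Sigma'=\max_i\sigma_{x_i}(U_i)$. Here the $U_i$ are Gamma variables of shape $n_i$ and rate $N$, independent of $X$. Since $k$ and the $h_i$ are bounded, $N(\lambda)$ can be chosen so that $E\max_iU_i^2\le C$ and so that, with probability at least $1-\lambda$,
$$w(A_i)+\lambda\le\sqrt{2U_i}\le w(A_i)+3\lambda\quad\text{for all }i.$$
Conditioning on the $U_i$ and using Lemmas 5.1 and 2.2, we obtain (5.1) with $\Sigma'$ in place of $\Sigma$. A small enough $\lambda=\lambda(\varepsilon)$ gives the required accuracy. $\square$

## 6. Proof of Theorem 5

We use the following standard facts about the process on $(F,R,\mu)$; see [8, 9, 19, 21] and [22, Section 3].

- The occupation formula $\int_0^tf(X_s)\,ds=\int fL_t\,d\mu$ holds.
- For fixed $x$ and $u>0$, almost surely $\sigma_x(0)$ is the hitting time of $x$, and $\sigma_x(u)=\inf\{t:L_t(x)\ge u\}<\infty$.
- Let $\nu$ be a probability measure with finite support $B$. The time change of $X$ by $\int L_t\,d\nu$ is the chain on $B$ with resistances $R|_{B\times B}$ and stationary law $\nu$. Its local times are the time-changed $L$.
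- Joint continuity of $L$ is equivalent to continuity of the Gaussian process whose covariance is the $1$-potential density. The squared increments of that process are comparable to $R$, by the Poincaré inequality on $F$. So this is also equivalent to continuity of $\eta$.

Start $X$ at $\rho$. Let $B_n$ be finite sets that contain $\rho$ and at least one other point, and that increase to a dense set $B$. Let $\nu_n$ be the image of $\mu$ under a nearest-point map onto $B_n$. It has support $B_n$. By continuity of $L$,
$$A^n(t):=\int L_t\,d\nu_n\to t$$
locally uniformly, almost surely.

Put $S^n_\delta=\max_{x\in B_n}\sigma_x(\delta)$, which increases to $S_\delta=\sup_{x\in B}\sigma_x(\delta)$. For the trace chain on $B_n$, the time $\tau_\delta$ equals $A^n(S^n_\delta)$. The expected cover times of these chains are bounded above and below, because $0<w(B_1)\le w(B_n)\le w(F)<\infty$.

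Lemma 2.2 and Fatou's lemma show that $S_\delta<\infty$ a.s. for every $\delta$. Theorem 1 and Fatou's lemma then give
$$E[S_\delta-S_0]\to0\quad\text{as }\delta\downarrow0.$$
By continuity, $L_{S_\delta}\ge\delta$ on all of $F$. Hence $T[0]\le S_\delta$ for every $\delta>0$, and therefore $T[0]\le S_0\le\tau_{\rm cov}$ almost surely. We also see that $T[\alpha]<\infty$ a.s. for every bounded $\alpha$.

Conversely, suppose $L_t(x)>0$. The atomless measure $dL_s(x)$ has uncountable support in $(0,t)$, so this support contains a continuity time $s$ of $X$. If $X_s\ne x$, the occupation formula and the continuity of $L$ would make $L_\cdot(x)$ constant near $s$. So $X_s=x$. This argument holds for all $x$ simultaneously, and gives $\tau_{\rm cov}\le T[0]$. $\square$

## 7. Scaling limits

### 7.1 Local times at finitely many points

In a finite chain, let $f$ be the potential of the unit current from $x$ to $y$. Its oscillation and its energy both equal $R(x,y)$. The process
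$$\mathcal M_t=L_t(x)-L_t(y)+f(X_t)-f(X_0)\tag{7.1}$$
is a martingale, with $E\mathcal M_t^2\le2R(x,y)\max_zEL_t(z)$. Averaging $E\mathcal M_t=0$ over $y\sim\mu$ gives $EL_t(x)\le t+R_*$. Doob's inequality then yields
$$E\sup_{s\le t}|L_s(x)-L_s(y)|\le R(x,y)+C\sqrt{R(x,y)(t+R_*)}.\tag{7.2}$$

**Lemma 7.1.** If $x^n_i\in V_n$ and $x^n_i\to x_i$ for $i\le k$, then $(X^n,(L^n_\cdot(x^n_i))_i)\Rightarrow(X,(L_\cdot(x_i))_i)$, with the local times converging locally uniformly. For any $u_i>0$, the times $\sigma^n_{x^n_i}(u_i)$ converge jointly with these to $\sigma_{x_i}(u_i)$.

*Proof.* Let $f_r=(r-\operatorname{dist}(\cdot,x_i))_+$. The processes $\int_0^tf_r(X^n_s)\,ds/\int f_r\,d\mu_n$ converge jointly with $X^n$ to their analogues for $X$.

These processes are averages of local times near $x_i$. By (7.2), they approximate $L^n_\cdot(x^n_i)$ as $n\to\infty$ and then $r\downarrow0$. Their limits approximate $L_\cdot(x_i)$ by continuity. This proves the first claim. The second follows because $\sigma_{x_i}(u_i)=\inf\{t:L_t(x_i)\ge u_i\}$ a.s. $\square$

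### 7.2 Proof of Theorem 6(a)

The function $\alpha$ is bounded. By Lemma 2.2, the expected cover times are bounded above and below.

**Choice of covers.** Fix $\lambda,s\in(0,1)$. For each $y\in F$ choose $r(y)<s$ with
$$\limsup_nw\big(V_n\cap B(y,r(y))\big)\le\alpha(y)+\lambda.$$
Finitely many balls $B(y,r(y)/2)$ cover $F$. Take $r$ less than a quarter of each of the corresponding radii $r(y)$. Let $B(z_i,r)$, $i\le N$, be a minimal cover of $F$ with centres in $F$. Each $B(z_i,2r)$ then lies in some $B(y_i,r(y_i))$.

Since $\eta$ is continuous, Sudakov's theorem [16, Corollary 3.19] gives $r\log N\to0$ as $r\downarrow0$. So we may also require
$$Ne^{-\lambda^2/32r}\le s,\qquad r\log(2N)\le s^2.$$

Put $A^n_i=V_n\cap B(z_i,2r)$ and $a_i=\sup_{F\cap B(z_i,2r)}\alpha$. Choose $x^n_i\in A^n_i$ with $x_i^n\to z_i$. For large $n$, the sets $A^n_i$ cover $V_n$, and any two points of $V_n$ within resistance $r/2$ lie in a common one. By regularity, for large $n$,
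$$a_i-\lambda\le w(A^n_i)\le\alpha(y_i)+2\lambda.\tag{7.3}$$

**The cover time.** Let $\Sigma^n=\max_i\sigma^n_{x^n_i}(h_i^2/2)$ with $h_i=w(A^n_i)+2\lambda$. By Lemma 5.1,
$$P(\tau^n_{\rm cov}\le\Sigma^n\le\tau^n_\delta)\ge1-12s,\qquad\delta=25\lambda^2/2.$$
Define $\Sigma^n_-$ and $\Sigma^n_+$ in the same way, with $h_i$ replaced by $a_i+\lambda$ and $\alpha(y_i)+4\lambda$ respectively. By (7.3), $\Sigma^n_-\le\Sigma^n\le\Sigma^n_+$. By Lemma 7.1, $(X^n,\Sigma^n_-,\Sigma^n_+)$ converges in law to the corresponding triple $(X,\Sigma_-,\Sigma_+)$.

Let $\Omega_s$ be the event that $\sqrt{2L_t}$ varies by at most $\lambda/2$ over distances at most $s$, for all $t\le T[\alpha+5\lambda]+1$. For fixed $\lambda$, $P(\Omega_s)\to1$ as $s\downarrow0$. On $\Omega_s$,
$$T[\alpha]\le\Sigma_-\le\Sigma_+\le T[\alpha+5\lambda].$$
For the last inequality, compare $z_i$ with $y_i$. For the first, compare each $x\in F$ with a centre $z_i$ within distance $r$ of it.

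Hence, for any $1$-Lipschitz function $\Phi$ bounded by $1$,
$$\begin{aligned}\limsup_n\big|E\Phi(X^n,\tau^n_{\rm cov})-E\Phi(X,T[\alpha])\big|\le C\Big(&s+P(\Omega_s^c)+\limsup_nE[\tau^n_\delta-\tau^n_{\rm cov}]\\&+E\big[1\wedge(T[\alpha+5\lambda]-T[\alpha])\big]\Big).\end{aligned}$$
Let $s\downarrow0$ and then $\lambda\downarrow0$. The third term vanishes by Theorem 1. For the fourth, $\sqrt{2L_t}-\alpha$ is lower semicontinuous on the compact space $F$, so it has a positive minimum whenever it is positive. Thus $T[\alpha+5\lambda]\downarrow T[\alpha]$.

This proves the convergence in law. Convergence of moments follows from Lemma 2.2. $\square$

We record the Gaussian counterpart of this argument. By (G), with the same covers,
$$E\max_i\Big|\max_{A^n_i}\eta_n-\eta_n(x^n_i)-w(A^n_i)\Big|\le C\sqrt{r\log(2N)}\le Cs.\tag{7.4}$$
With the fields pinned at the roots, the Gaussian vectors $(\eta_n(x^n_i))_i$ converge to $(\eta(z_i))_i$. Use (7.3) and the continuity of $\eta$, and let $s,\lambda\downarrow0$. Under the hypotheses of (a), this gives
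$$w(V_n)\to E\max_F(\eta+\alpha).\tag{7.5}$$

### 7.3 Proof of Theorem 6(b)

First observe that tightness of $\tau^n_{\rm cov}$ implies $\sup_nw(V_n)<\infty$. Indeed, $L^n_{\tau^n_{\rm cov}}(\rho_n)$ is then tight by Lemma 7.1, and Lemma 2.1 applies with $A=V_n$.

**2 implies 1 and 4.** If $\alpha\equiv0$, the sequence is regular. Also, $F$ is covered by finitely many open balls $B$ with $\limsup_nw(V_n\cap B)\le1$, so $w(V_n)$ is bounded. Apply (7.5), part (a) and Theorem 5.

**Each of 1 and 4 implies 2.** In both cases $w(V_n)$ is bounded. Suppose $\alpha(x_0)>0$. Choose $n_k$ so that $w(V_{n_k}\cap B(x_0,1/k))$ is bounded away from zero, and pass to a further regular subsequence. Its function, again denoted $\alpha$, satisfies $\alpha(x_0)>0$.

A centred Gaussian measure on $C(F)$ charges every neighbourhood of zero. So with positive probability $\max_F\eta<\eta(x_0)+\alpha(x_0)$. By (7.5), condition 1 fails.

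Next let $u=\alpha(x_0)^2/4$, and let $\ell$ be the local time accumulated between $H_{x_0}$ and $\sigma_{x_0}(u)$. This field is continuous, and $E\ell(y)=u$ for all $y$. So each $y$ has a neighbourhood on which, with positive probability, $\ell$ is bounded below by some positive constant. Finitely many such neighbourhoods cover $F$. Harris's inequality, applied on finite subsets and extended by continuity, gives $P(\min_F\ell>0)>0$. On that event,
$$T[0]\le\sigma_{x_0}(u)<\sigma_{x_0}(2u)\le T[\alpha].$$
Since always $T[0]\le T[\alpha]$, these two times have different laws. By part (a) and Theorem 5, condition 4 fails.

**2 implies 3.** Write $\operatorname{mod}_r(f)=\max_{R_n(x,y)\le r}|f(x)-f(y)|$. By (7.3) and (7.4), applied to $\pm\eta_n$, we have $\operatorname{mod}_r(\eta_n)\to0$ in $L^1$ as $n\to\infty$ and then $r\downarrow0$. Gaussian concentration gives the same in $L^2$.

Let $\ell=L^n_{\sigma}$, where $\sigma=\sigma^n_{\rho_n}(u)$. By (RK), $2\ell=(\tilde\eta+h)^2-\eta^2$. Cauchy–Schwarz then gives $E\operatorname{mod}_r(\ell)\to0$ in the same iterated limit.

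We finish with a martingale argument as in [19]. Since $X^n_\sigma=\rho_n$, the martingale (7.1) equals $\ell(x)-\ell(y)$ at time $\sigma$. So for $t\le\sigma$,
$$\operatorname{mod}_r(L^n_t)\le r+E[\operatorname{mod}_r(\ell)\mid\mathcal F_t].$$
Doob's maximal inequality gives equicontinuity up to time $\sigma$. Finally, $P(\sigma\le t)\le(t+\max R_n)/u$, so we may let $u\to\infty$.

**3 implies 4.** Condition 3 and Lemma 7.1 give $\min_{V_n}L^n_t\Rightarrow\min_FL_t$ for each $t$. Hence
$$\liminf_nP(\tau^n_{\rm cov}\le t)\ge P(\min_FL_t>0)\ge P(T[0]<t).$$
Thus $\tau^n_{\rm cov}$ is tight, and each subsequential limit is stochastically at most $T[0]$. By part (a), each such limit has the law of some $T[\alpha]\ge T[0]$. It therefore has the law of $T[0]=\tau_{\rm cov}$. $\square$

### 7.4 Proof of Corollary 7

Rescaling time by the convergent total masses reduces the claim to probability measures. Let $N_n(r)$ be the number of resistance balls of radius $r$ needed to cover $V_n$. The entropy condition of [21, 22] implies that
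$$\log N_n(2^{-k})\le2^{k/2}\quad\text{for all }k\ge k_n,$$
where $(k_n)$ is bounded in the deterministic case and tight in the random case.

In the deterministic case, Dudley's entropy bound gives $w(A)\le Cr^{1/4}$ for subsets $A\subset V_n$ of sufficiently small resistance diameter $r$. So $\alpha\equiv0$. The covering bound passes to $F$, up to constants, so $\eta$ is continuous. Theorem 6 now applies.

In the random case, apply Skorokhod's representation, along subsequences, to the spaces together with $k_n$. The deterministic result then holds almost surely, and we average over the networks.

The same limit holds for discrete-time walks with $|V_n|\to\infty$. Indeed, the cover time of the rate-one walk is a sum of independent unit exponentials, one for each of the at least $|V_n|-1$ steps needed to cover. $\square$
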